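\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\bf Proof:\ }}{\hfill$\Box$\medskip}

\newcommand{\SP}{\rightsquigarrow}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\FILL}{\mbox{\tt fill}}
\newcommand{\RESET}{\mbox{\tt reset}}
\newcommand{\birth}{\mathit{birth}}
\newcommand{\Top}{\mathit{top}}
\newcommand{\dist}{\mathit{dist}}

\begin{document}

\title{Deterministic fully dynamic all-pairs shortest paths\\ in $O(n^2)$ space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We give a deterministic algorithm that maintains all distances and shortest paths in a directed graph with real edge weights and at most $n$ vertices, under vertex insertions and deletions, in $O(n^2\log^3 n)$ amortized time per update and $O(n^2\log^3 n)$ space. For any fixed $\epsilon>0$, the space can be lowered to the optimal $O(n^2)$, with an amortized update time of $O(n^{2+\epsilon})$. Up to logarithmic factors, this answers a question of Demetrescu and Italiano, whose algorithm takes $O(n^2\log^3 n)$ amortized time but needs cubic space. Like the static algorithm analyzed by Peres, Sotnikov, Sudakov and Zwick, ours examines \emph{locally shortest paths} without storing them. The analysis rests on the fact that the locally shortest paths leaving a fixed source form a matrix in which a deletion touches only one row and one column.
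\end{abstract}

\section{Introduction}\label{S-intro}

In the \emph{fully dynamic All-Pairs Shortest Paths} (APSP) problem, a directed graph with real edge weights and no negative cycles changes through \emph{updates}. An update inserts or deletes a vertex together with all its edges. (Two updates can therefore change the weights of any set of edges that touch one vertex.) After each update we must have the matrix of distances, and pointers from which shortest paths can be read. We let $n$ be an upper bound on the number of vertices. One update may change $\Omega(n^2)$ distances, and the matrix occupies $\Omega(n^2)$ words, so quadratic time and quadratic space are the best one can hope for.

King \cite{King99} obtained an amortized update time of $\Ot(n^{2.5}\sqrt{W})$ for positive integer weights bounded by~$W$, and King and Thorup \cite{KiTh01} reduced the space used by her algorithm. Demetrescu and Italiano \cite{DeIt04} reached an amortized time of $O(n^2\log^3 n)$ for non-negative real weights. Thorup \cite{Thorup04} simplified their algorithm, allowed negative weights, and improved the bound to $O(n^2\log^2 n)$, or less for sparse graphs. Both algorithms are deterministic. Both store \emph{locally shortest paths}, or \emph{LSPs}, which are paths that become shortest paths when either end edge is removed. A dense graph may have $\Theta(n^3)$ LSPs: if the graph is complete and all weights lie in $[1,2)$, every path of two edges is one. These algorithms therefore need cubic space.

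A second line of work bounds the time of each single update. Thorup \cite{Thorup05} obtained $\Ot(n^{2.75})$ time. Abraham, Chechik and Krinninger \cite{AbChKr17} obtained $\Ot(n^{8/3})$ using randomization, and Chechik and Zhang \cite{ChZh23} obtained $\Ot(n^{2+41/61})$ deterministically. These algorithms also use cubic space or more. Probst Gutenberg and Wulff-Nilsen \cite{GuWu20} were the first to make both the time and the space truly subcubic for general weights, even in the amortized sense. With $\Ot(n^2)$ space, their update time is $\Ot(n^{2.75})$ deterministically and $\Ot(n^{8/3})$ with randomization. Mao \cite{Mao24} gave a Monte Carlo algorithm with $\Ot(n^{2.5})$ update time and $\Ot(n^2)$ space.

Peres, Sotnikov, Sudakov and Zwick \cite{PSSZ13} studied LSPs in complete graphs with independent uniform weights. They proved that there are only $O(n^2)$ of them, with high probability, and deduced that the static problem can then be solved in $O(n^2)$ time. Their static algorithm, adapted from \cite{DeIt06}, generates every LSP from lists of one-edge extensions, examines it, and forgets it. It uses $O(n^2)$ space on every graph, however many LSPs there are. Their dynamic algorithm, in contrast, stores all LSPs. It is fast because a \emph{random} update destroys few of the stored paths.

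Demetrescu and Italiano \cite{DeIt04} asked whether the space of their dynamic algorithm can be reduced to $O(n^2)$. Probst Gutenberg and Wulff-Nilsen \cite{GuWu20} describe the task of achieving $\Ot(n^2)$ amortized time together with $\Ot(n^2)$ space as a central open question of the area. We achieve this in the original setting of the question: our algorithm is deterministic, and it only adds, subtracts and compares the real weights. For any integer $2\le r\le n$, and $\ell=\lceil\log_r n\rceil$, it has
\[
\mbox{amortized update time } O(n^2r^2\ell^3)\qquad\mbox{and}\qquad\mbox{space } O(n^2\ell^3).
\]
For $r=2$ both bounds are $O(n^2\log^3 n)$. For $r=\lceil n^{\epsilon/2}\rceil$ the space is $O(n^2)$ and the time is $O(n^{2+\epsilon})$. We do not obtain $O(n^2)$ space and a polylogarithmic overhead in time simultaneously.

Our starting point is the implicit representation of LSPs in \cite{PSSZ13}. The obstacle to using it dynamically is that a destroyed shortest path may have to be replaced by an LSP that was examined, and forgotten, long ago. Searching for it costs $\Theta(n)$ time per pair of vertices. We therefore remember a few LSPs for each pair, chosen so that \emph{every} deletion destroys few of those that are expensive to replace. This gives us, against an adversary, the property that \cite{PSSZ13} get from randomness. Such a choice is possible for the following reason. Arrange the LSPs that leave a fixed source in a matrix, with rows indexed by their last vertex and columns by their second vertex. A deletion then erases entries in only one row and one column, regardless of how many edges the paths have.

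Several other ingredients are borrowed. The basic properties of LSPs, and the use of a largest identifier to break ties, come from \cite{DeIt04}. Limiting the number of stored paths through a vertex, and treating overloaded vertices separately, is the \emph{congestion} technique of \cite{Thorup05,AbChKr17,GuWu20}. There a path is charged to all its vertices, while here it is charged to a single column. Grouping new objects into batches is due to Bentley and Saxe \cite{BeSa80}. Our reduction of insertions to deletions follows Thorup \cite{Thorup04}, who builds on Henzinger and King \cite{HeKi01}.

Section~\ref{S-LSP} collects the facts we need about LSPs. Section~\ref{S-rows} shows how to maintain the row minima of an implicit matrix in nearly linear space. Section~\ref{S-layer}, the main section, combines the two into an algorithm for deletions, and Section~\ref{S-full} adds insertions. Section~\ref{S-concl} contains some remarks and open problems.

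\section{Locally shortest paths}\label{S-LSP}

Every vertex has a name in $\{1,\ldots,n\}$, where $n\ge2$, which it keeps until it is deleted. We identify vertices with their names. The graph has no loops or parallel edges, and $c(u,v)$ is the weight of the edge $u\to v$. A \emph{walk} may repeat vertices, but a \emph{path} may not. A word of memory holds a real number or an integer of $O(\log n)$ bits.

\subsection{Breaking ties}

For a walk $\pi$, let $c(\pi)$ be its length and $|\pi|$ its number of edges. Let $\sigma(\pi)$ be the sum of $2^x$ over its internal vertices~$x$, counted with multiplicity. We compare walks with the same endpoints lexicographically by $(c(\pi),|\pi|,\sigma(\pi))$. Removing a cycle makes a walk smaller in this order. Hence, if $v$ is reachable from~$u$, a least walk from $u$ to $v$ exists and is a path. From now on, only such a path is called a \emph{shortest path}.

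The algorithm never computes $\sigma$. It works with the \emph{key}
\[
\kappa(\pi)\;=\;\bigl(c(\pi),\,|\pi|,\,\Top(\pi)\bigr),
\]
where $\Top(\pi)$ is the largest internal vertex of $\pi$, or $0$ if there is none. Keys are also compared lexicographically.

\begin{lemma}\label{L-unique}
Subpaths of shortest paths are shortest paths. If $v$ is reachable from $u$, the shortest path from $u$ to $v$ is unique, and no path from $u$ to $v$ has a smaller key.
\end{lemma}

\begin{proof}
Replacing a subpath by a smaller walk with the same endpoints makes the whole walk smaller. This proves the first claim. Two shortest paths from $u$ to $v$ have the same value of $\sigma$, and hence the same internal vertices. By the first claim, the position of such a vertex $x$ on either path is the number of edges on a shortest path from $u$ to~$x$. The two paths thus coincide.

Finally, let $\pi$ be the shortest path and let $\pi'$ be a path with the same endpoints, length and number of edges. Then $\sigma(\pi)\le\sigma(\pi')$. Both are sums of distinct powers of two, so $\Top(\pi)\le\Top(\pi')$.
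\end{proof}

We write $u\SP v$ for the shortest path from $u$ to $v$, which is empty if $u=v$. For $u\ne v$, its second vertex is $p[u,v]$ and its next to last vertex is $q[u,v]$.

\subsection{The effect of a deletion}

\begin{definition}[Locally shortest paths \cite{DeIt04}]
Let $\pi$ be a path with at least two edges. Its \emph{prefix} is $\pi$ without its last edge, and its \emph{suffix} is $\pi$ without its first edge. We call $\pi$ an \emph{LSP} if both are shortest paths.
\end{definition}

It is convenient here not to count single edges as LSPs. Every shortest path with at least two edges is an LSP. The next lemma is essentially from \cite{DeIt04}.

\begin{lemma}\label{L-basic}
\begin{enumerate}
\item[(i)] An LSP from $u$ to $v$ with an internal vertex $x$ consists of $u\SP x$ followed by $x\SP v$.
\item[(ii)] Distinct LSPs with the same endpoints have distinct keys.
\item[(iii)] Every vertex lies on at most $3n^2$ LSPs.
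\end{enumerate}
\end{lemma}

\begin{proof}
The part of the LSP up to $x$ is contained in its prefix, and the part from $x$ on is contained in its suffix. So (i) follows from Lemma~\ref{L-unique}. An LSP is thus determined by its endpoints and any one of its internal vertices. Taking this vertex to be $\Top(\pi)$ gives (ii). It also follows that each vertex is the first vertex of at most $n^2$ LSPs, the last vertex of at most $n^2$, and an internal vertex of at most~$n^2$.
\end{proof}

In particular, for each $s$ there is at most one LSP from $u$ to $v$ with second vertex $s$, namely $u\to s\SP v$. We place it in row $v$ and column $s$ of a matrix that belongs to the source~$u$.

When a vertex $x$ is deleted, shortest paths that avoid $x$ remain shortest, and so LSPs that avoid $x$ remain LSPs. The others are located by the following lemma.

\begin{lemma}\label{L-column}
Let $x\ne u$. Every LSP that starts at $u$ and contains $x$ lies in row $x$ or in column $p[u,x]$ of the matrix of~$u$.
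\end{lemma}

\begin{proof}
If $x$ is its last vertex, the LSP lies in row~$x$. Otherwise it begins with $u\SP x$, by Lemma~\ref{L-basic}(i), and so its second vertex is $p[u,x]$.
\end{proof}

\section{Row minima in small space}\label{S-rows}

For the rest of the paper we fix an integer $2\le r\le n$ and let $\ell=\lceil\log_r n\rceil$. Thus $r^{\ell-1}<n\le r^\ell$.

Let $A$ be an $n\times n$ matrix in which each entry is either absent, or present with a value from a totally ordered set. The matrix is not stored, but any entry can be \emph{probed} in constant time. An \emph{erasure} removes all entries of one row and some entries of one column. We are told the row and the column, but not which entries of the column were removed. Our goal in this section is to report the minimum of every row after every erasure.

The data structure has levels $i=0,\ldots,\ell-1$. Level $i$ consists of:

\smallskip
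$\quad H_i$ -- A set of \emph{marked} columns, kept both as a list and as a bit vector.

$\quad W_i[v]$ -- For each row $v$, the position of an entry of this row, called its \emph{witness}, or $nil$.

$\quad N_i[s]$ -- For each column $s$, a counter.

\smallskip\noindent
The \emph{capacity} of level $i$ is $m_i=\lceil n/r^i\rceil$. We let $H_\ell$ be the set of all columns and let $W_\ell[v]=nil$ for every~$v$. There are two procedures.

\begin{description}
\item[$\FILL(i,v)$.] Consider the entry $W_{i+1}[v]$, unless it is $nil$, and the present entries of row $v$ in the columns of $H_{i+1}\setminus H_i$. Let $W_i[v]$ be a least one of them, or $nil$ if there are none. If the chosen entry is $W_{i+1}[v]$, call it \emph{inherited}. Otherwise call it \emph{fresh}, increment the counter $N_i[s]$ of its column~$s$, and add $s$ to $H_i$ if the counter reaches $m_i$.
\item[$\RESET(i)$.] Empty $H_i$, set the counters of level $i$ to zero, and call $\FILL(i,v)$ for each row $v$ in turn.
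\end{description}

The structure is built by calling $\RESET(i)$ for $i=\ell-1,\ldots,0$. To handle the $d$-th erasure we go through the levels in the same order. If $r^i$ divides $d$, we call $\RESET(i)$. Otherwise we probe all witnesses of level $i$, and call $\FILL(i,v)$ for each row $v$ whose witness was removed.

\begin{lemma}\label{L-witness}
Once level $i$ has been processed, each of its witnesses is present. Moreover, if row $v$ has a present entry in a column outside $H_i$, then $W_i[v]$ is not $nil$ and is at most this entry.
\end{lemma}

\begin{proof}
We use downward induction on $i$. The claim is vacuous for $i=\ell$. A column outside $H_i$ either lies in $H_{i+1}\setminus H_i$, where $\FILL(i,v)$ inspects it, or lies outside $H_{i+1}$, where $W_{i+1}[v]$ accounts for it. So the claim holds for row $v$ just after $\FILL(i,v)$. It is not affected by the growth of $H_i$, or by the removal of entries other than the witness. If the witness is removed, or $H_i$ is emptied, the row is filled again.
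\end{proof}

\begin{lemma}\label{L-load}
Once level $i$ has been processed, each column contains at most $4n/r^i$ of its witnesses.
\end{lemma}

\begin{proof}
A marked column receives no further fresh witnesses until the next reset. Hence each column contains at most $m_i$ fresh witnesses of level~$i$.

An inherited witness $W_i[v]$ is still equal to $W_{i+1}[v]$. Indeed, $W_{i+1}[v]$ changes only when this entry is removed or when level $i+1$ is reset, and in both cases $\FILL(i,v)$ is called too. By induction, a column contains at most $\sum_{j=i}^{\ell-1}m_j$ witnesses of level~$i$. As $r^j<n$ for $j<\ell$, we have $m_j\le 2n/r^j$, and the sum is at most $4n/r^i$.
\end{proof}

\begin{lemma}\label{L-marked}
At all times, $|H_i|\le 5r^i$ for $0\le i\le \ell$.
\end{lemma}

\begin{proof}
This is clear for $i=\ell$. For $i<\ell$, a reset creates at most $n$ fresh witnesses. Fewer than $r^i$ erasures are handled before the next reset. By Lemma~\ref{L-load}, each of them creates at most $4n/r^i$ fresh witnesses, since the erased row gets none. The counters thus sum to at most $5n$, and the counter of a marked column is at least $n/r^i$.
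\end{proof}

\begin{theorem}\label{T-rows}
Given a list of the $z$ present entries of $A$, the structure can be built in $O((n+z)\ell)$ time, after which the list is not needed. It occupies $O(n\ell)$ space. It handles any $d$ erasures in $O(dnr\ell)$ total time, and reports the minimum of every row after each of them.
\end{theorem}

\begin{proof}
During the construction we group the list by rows, and let $\FILL(i,v)$ scan the list of row~$v$. This takes $O(n+z)$ time per level.

Later calls to $\FILL(i,v)$ scan $H_{i+1}$ instead, in $O(r^{i+1})$ time by Lemma~\ref{L-marked}. A reset of level $i$ thus takes $O(nr^{i+1})$ time, and there are $\lfloor d/r^i\rfloor$ such resets. Any other erasure causes $O(n)$ probes of witnesses and, by Lemma~\ref{L-load}, at most $1+4n/r^i$ calls to $\FILL$ at level~$i$. The total time is $O(dnr)$ per level.

By Lemma~\ref{L-witness}, the minimum of row $v$ is either $W_0[v]$ or lies in one of the at most five columns of~$H_0$.
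\end{proof}

\section{Handling deletions without storing locally shortest paths}\label{S-layer}

We next describe a structure, called a \emph{layer}, that maintains the shortest paths of a graph $G$ under fewer than $r^\ell$ vertex deletions. The layer is created at time $0$, and the $d$-th deletion occurs at time~$d$.

A set $C$ of $k$ vertices of $G$, the \emph{centers}, is specified at time~$0$. A path is \emph{central} if it contains a center, possibly as an endpoint. The shortest paths of $G-C$ are called \emph{base paths}. At each time $0,1,\ldots$ we assume that the layer is given:
\begin{itemize}
\item access, in constant time, to the key, second vertex and next to last vertex of each base path of the current graph;
\item a \emph{potential} $h$ such that $c(u,v)+h(u)-h(v)\ge0$ for every edge of the current graph.
\end{itemize}
Both are supplied in Section~\ref{S-full}.

\subsection{An implicit representation}

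The layer keeps a \emph{table} of shortest paths. Paths in the table, and empty paths, are said to be \emph{known}. Subpaths of known paths will always be known, and between deletions all shortest paths will be known. For a non-empty known path $u\SP v$ the table holds its key, $p[u,v]$, $q[u,v]$, a bit that tells whether it is central, and the time $\birth[u,v]$ at which it entered the table. As in the static algorithm of \cite{PSSZ13}, each known path $s\SP t$ also has two lists:

\smallskip
$\quad L[s,t]$ -- The vertices $a$ such that $a\to s\SP t$ is a known shortest path.

$\quad R[s,t]$ -- The vertices $b$ such that $s\SP t\to b$ is a known shortest path.

\smallskip\noindent
A non-empty known path $u\SP v$ contributes the item $u$ to $L[p[u,v],v]$ and the item $v$ to $R[u,q[u,v]]$, and keeps pointers to both. The lists thus have total size $O(n^2)$. Each list is split into two doubly linked parts, one for centers and one for other vertices. New items are put at the front, so each part is sorted by the birth of the corresponding paths, newest first.

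An LSP is \emph{known} if its prefix and suffix are known. Its \emph{birth} is the later of their births. For a source $u$ and an interval $I$ of times, define a matrix $A_{u,I}$ as follows. The entry in row $v$ and column $s$ is present if $u\to s\SP v$ is a known central LSP whose birth is in~$I$. Its value is the key of this LSP.

\begin{lemma}\label{L-access}
An entry of $A_{u,I}$ can be probed in constant time. If $I$ ends at the current time, the $z$ present entries of $A_{u,I}$ can be listed in $O(n+z)$ time.
\end{lemma}

\begin{proof}
We claim that $u\to s\SP v$ is a known LSP if and only if $u,s,v$ are distinct, $s\SP v$ is known, and, for $t=q[s,v]$, the path $u\SP t$ is known, is non-empty, and has $p[u,t]=s$. By Lemma~\ref{L-unique}, the last condition says precisely that $u\SP t$ is $u\to s\SP t$, the required prefix. As this prefix is a path and $v\ne u$, no vertex is repeated. The key, birth and centrality of the LSP follow from those of $u\SP t$ and $s\SP v$, together with $c(u,s)$ and~$s$.

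To list the entries, go over the non-empty known paths $u\SP t$, and let $s=p[u,t]$. The known LSPs with prefix $u\SP t$ are obtained by appending a vertex $v\ne u$ of $R[s,t]$. If $u\SP t$ is central we scan both parts of $R[s,t]$, and otherwise only the part that holds centers. If $\birth[u,t]\in I$ we scan these parts in full. Otherwise we stop in each part at the first $v$ with $\birth[s,v]\notin I$. For each $t$, all but $O(1)$ of the scanned items give present entries.
\end{proof}

\subsection{Batches}

A deletion creates LSPs as well as destroying them, whereas Theorem~\ref{T-rows} allows only erasures. We therefore group the LSPs by their births. Suppose that times $0,\ldots,D-1$ have been processed, where $D\le r^\ell$. Let $D_i$ be $D$ rounded down to a multiple of $r^i$, so that $D_0=D$ and $D_{\ell+1}=0$. The \emph{batches} are the non-empty intervals among
\[
I_i\;=\;[D_{i+1},D_i)\;,\qquad i=0,\ldots,\ell\;.
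\]
They partition $\{0,\ldots,D-1\}$. For each batch $I$ and each source $u$, the layer keeps the structure of Theorem~\ref{T-rows} for the matrix $A_{u,I}$.

\begin{lemma}\label{L-batches}
Each time $D$ increases by one, exactly one new batch is formed, and it ends at time $D-1$. Any given time belongs to at most $r(\ell+1)$ of the batches ever formed.
\end{lemma}

\begin{proof}
Let $i$ be the largest index such that $r^i$ divides the new value of~$D$. The intervals with index above $i$ do not change, those with index below $i$ become empty, and $I_i$ becomes $[D_{i+1},D)$. If $I_i$ contains the time $\tau$, then $\tau<D<D_{i+1}+r^{i+1}\le\tau+r^{i+1}$. For given $\tau$ and $i$, at most $r$ multiples $D$ of $r^i$ satisfy this.
\end{proof}

\subsection{The algorithm}

While it processes a deletion, the layer keeps at most one \emph{candidate} path for each pair $(u,v)$ whose shortest path is not known. A candidate is represented by its key, its second and next to last vertices, and its centrality bit.

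When a path from $u$ to $v$ is \emph{offered}, it is ignored if $u\SP v$ is known. Otherwise it becomes the candidate of $(u,v)$, unless the present candidate is at least as good. Here a smaller key is better, and of two paths with equal keys, one offered as a base path is worse than one that is not.

The pairs that have candidates are kept in a Fibonacci heap \cite{FrTa87}, ordered by the priorities of their candidates. The \emph{priority} of a path $\pi$ from $u$ to $v$ is $(c(\pi)+h(u)-h(v),\,|\pi|)$, compared lexicographically. Note that a proper subpath of $\pi$ has a strictly smaller priority than~$\pi$.

The deletion of $x$ at time $d$ is processed as follows. At time $0$ we start with an empty table and no batches, and perform Steps 3--5 only.

\begin{enumerate}
\item For each $u\ne x$, let $s_u=p[u,x]$, or an arbitrary column if $x$ is not reachable from~$u$. Remove all paths that contain $x$ from the table, and remove their items from the lists. Discard the row minima structures of the source~$x$.
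\item For each remaining source $u$ and each batch $I$, report an erasure in row $x$ and column $s_u$ to the structure of $A_{u,I}$. Obtain its row minima.
\item For each pair $(u,v)$ whose shortest path is not known, offer those of the following that exist: the edge $u\to v$, the base path from $u$ to $v$, and the minimum of row $v$ of $A_{u,I}$ for each batch~$I$.
\item While the heap is not empty, extract a pair $(u,v)$ of least priority. Enter its candidate $\pi$ into the table and the lists, with birth~$d$. Then offer the following paths:
\begin{itemize}
\item $\pi\to b$, for each $b\ne u$ in $R[p[u,v],v]$;
\item $a\to\pi$, for each $a\ne v$ in $L[u,q[u,v]]$.
\end{itemize}
If $\pi$ is not central, scan only the parts of these two lists that hold centers.
\item Set $D=d+1$ and discard the structures of the intervals that are no longer batches. For the new batch $I$, take the sources $u$ one at a time. List the entries of $A_{u,I}$, build its structure, and discard the list.
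\end{enumerate}

Step 4 is the main loop of the static algorithm of \cite{PSSZ13}, restricted to central LSPs. Provided that the table holds only shortest paths, the paths offered in this step are exactly the central LSPs with birth~$d$. Each is offered once, when the later of its prefix and suffix enters the table. None of them is kept, except as the current candidate of its pair.

\begin{lemma}\label{L-correct}
At the end of Step 4, the table holds exactly the non-empty shortest paths of the current graph.
\end{lemma}

\begin{proof}
We use induction on $d$. After Step 1 the table holds only shortest paths, and subpaths of known paths are known.

We first check that Step 2 is legitimate. Let $I$ be a batch. Paths entered into the table after $I$ was formed have births later than all times in~$I$. So $A_{u,I}$ gains no entries, and it changes only in Step~1. There it loses exactly the LSPs that contain~$x$. By Lemma~\ref{L-column}, this is an erasure in row $x$ and column~$s_u$. Step 2 therefore returns the true row minima.

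Now consider the start of an iteration of Step 4, or its termination. Assume that so far the table holds only shortest paths and that subpaths of known paths are known. Call a shortest path \emph{ready} if it is not known but all its proper subpaths are. We claim that every ready path $\rho$, say from $u$ to $v$, is the candidate of $(u,v)$.

To see that $\rho$ has been offered, consider three cases.
\begin{itemize}
\item If $\rho$ is an edge, or is not central, it was offered in Step 3. (A non-central shortest path of $G$ is also shortest in $G-C$.)
\item If $\rho$ is a central LSP with birth $d$, it was offered earlier in Step 4.
\item Otherwise $\rho$ is a central LSP with an earlier birth, so it is an entry of $A_{u,I}$ for some batch~$I$. By Lemmas~\ref{L-unique} and~\ref{L-basic}(ii) it is the unique minimum of its row, so it was offered in Step 3.
\end{itemize}
Every path offered for $(u,v)$ is a path of the current graph, and is an edge, an LSP or the base path. None has a smaller key than $\rho$, by Lemma~\ref{L-unique}. An edge or an LSP with the same key as $\rho$ is $\rho$ itself, by Lemma~\ref{L-basic}(ii) and the absence of parallel edges. If the base path has the same key but differs from $\rho$, then $\rho$ is central, and it wins the tie. This proves the claim.

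Suppose that the iteration extracts the pair $(u,v)$. The path $u\SP v$ is not known, so it has a ready subpath~$\rho$. If $\rho$ were a proper subpath, its priority would be smaller than that of $u\SP v$, which is at most that of the candidate of $(u,v)$. By the claim, $(u,v)$ would then not have been extracted. Hence $u\SP v$ is itself ready, and it is the path entered into the table. This preserves our assumption.

When the heap is empty there are no ready paths, by the claim, and so all shortest paths are known.
\end{proof}

\subsection{Time and space}

\begin{lemma}\label{L-births}
The number of central LSPs born at times $0,\ldots,d$ is at most $3n^2(k+d)$.
\end{lemma}

\begin{proof}
Each such LSP either still exists after time $d$, or was destroyed by the deletion of one of its vertices. By Lemma~\ref{L-basic}(iii), at most $3n^2k$ existing LSPs contain a center, and each deletion destroys at most $3n^2$ LSPs.
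\end{proof}

\begin{theorem}\label{T-layer}
A layer with $k$ centers can be created, and can process $d<r^\ell$ deletions, in $O((k+d+1)\,n^2r\ell^2)$ total time and $O(n^2\ell^2)$ space.
\end{theorem}

\begin{proof}
The targets $v$ for which $u\SP v$ contains $x$ form the subtree of $x$ in the tree defined by $q[u,\cdot]$. Step 1 thus takes $O(n^2)$ time. There are at most $n(\ell+1)$ row minima structures at any moment. By Theorem~\ref{T-rows}, Step 2 takes $O(dn^2r\ell^2)$ time over all deletions. Step 3 takes $O(n^2\ell)$ time.

Step 4 makes at most $n^2$ extractions from the heap, at a cost of $O(n^2\log n)=O(n^2r\ell)$. It also spends constant amortized time on each central LSP born at the current time. By Lemma~\ref{L-births}, the latter cost is $O((k+d)n^2)$ in total.

By Lemma~\ref{L-access} and Theorem~\ref{T-rows}, Step 5 takes $O(n^2\ell)$ time, plus $O(\ell)$ time for each listed LSP. By Lemma~\ref{L-batches}, an LSP is listed at most $r(\ell+1)$ times. By Lemma~\ref{L-births}, the listed LSPs cost $O((k+d)n^2r\ell^2)$ time in total.

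The table, the extension lists, the candidates and the heap take $O(n^2)$ space. So does the temporary list in Step 5, as it holds the entries of only one matrix. The row minima structures take $n(\ell+1)\cdot O(n\ell)$ space.
\end{proof}

\section{A fully dynamic algorithm}\label{S-full}

We start from the empty graph and number the updates $1,2,\ldots$. (A non-empty initial graph is built by at most $n$ insertions.) A vertex that reuses the name of a deleted vertex is regarded as new.

Suppose that $T$ updates have been made. For $0\le j\le\ell$, let $T_j$ be $T$ rounded down to a multiple of $r^j$. Let $G_j$ be the subgraph of the current graph induced by the vertices inserted during the first $T_j$ updates, and let $G_{\ell+1}$ be empty. Then $G_{j+1}\subseteq G_j$, and $G_0$ is the whole graph.

We keep $\ell+1$ layers. Layer $j$ maintains $G_j$, and its centers are the vertices of $G_j$ that are not in $G_{j+1}$. Its base paths are therefore the shortest paths of $G_{j+1}$, which it reads from the table of layer $j+1$. Layer $\ell$ has no base paths.

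Update $T$ begins by computing a potential, as in Johnson's algorithm \cite{Johnson77}. If $\dist$ is the distance matrix of a graph, then $h(v)=\min_u \dist(u,v)$ is a potential for this graph and all its subgraphs. For a deletion we use the distances before the update, which are held by layer~$0$. For the insertion of $x$ we first compute the new distances from the old ones, in $O(n^2)$ time:
\[
\dist'(u,x)=\min_y\,\{\dist(u,y)+c(y,x)\}\;,\qquad \dist'(x,v)=\min_y\,\{c(x,y)+\dist(y,v)\}\;,
\]
\[
\dist'(u,v)=\min\{\dist(u,v),\;\dist'(u,x)+\dist'(x,v)\}\;.
\]

We then visit the layers in the order $j=\ell,\ldots,0$. If $r^j$ divides $T$, we discard layer $j$ and create it anew. Otherwise, if the update deletes a vertex of $G_j$, we pass the deletion to layer~$j$. To implement this it suffices to store $T$ modulo $r^\ell$ and, for each vertex, the layer in which it is a center.

\begin{theorem}\label{T-main}
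Let $2\le r\le n$ and $\ell=\lceil\log_r n\rceil$. All distances and shortest paths in a directed graph with at most $n$ vertices, real edge weights and no negative cycles can be maintained deterministically, under vertex insertions and deletions, in $O(n^2r^2\ell^3)$ amortized time per update and $O(n^2\ell^3)$ space. A distance is reported in constant time, and a shortest path in constant time per edge.
\end{theorem}

\begin{proof}
Between two consecutive creations of layer $j$, none of $T_j,\ldots,T_\ell$ changes. During this period $G_j$ and $G_{j+1}$ only lose vertices, and layer $j$ receives fewer than $r^j\le r^\ell$ deletions. Since layer $j+1$ is visited before layer $j$, the base paths are always up to date. The assumptions of Section~\ref{S-layer} thus hold. By Lemma~\ref{L-correct} and downward induction on $j$, the table of layer $j$ holds the shortest paths of~$G_j$. Queries are answered from layer $0$, and the path $u\SP v$ is read by following the pointers $p[\cdot,v]$.

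For $j<\ell$, layer $j$ has at most $T_j-T_{j+1}<r^{j+1}$ centers. Layer $\ell$ has at most $n\le r^\ell$ centers. By Theorem~\ref{T-layer}, we may charge $O(r^{j+1}\cdot n^2r\ell^2)$ time to each creation of layer $j$, and $O(n^2r\ell^2)$ time to each deletion that it receives. We spread the first charge over the $r^j$ updates that lead up to the creation. The initial empty layers have no centers, and we charge them to the first update. Each update is then charged $O(n^2r^2\ell^2)$ by each of the $\ell+1$ layers.

Each layer uses $O(n^2\ell^2)$ space, and the edge weights take $O(n^2)$ more.
\end{proof}

Taking $r=2$, and then $r=\lceil n^{\epsilon/2}\rceil$, for which $\ell\le\lceil 2/\epsilon\rceil$, we get:

\begin{corollary}
Fully dynamic APSP with real edge weights has a deterministic algorithm with $O(n^2\log^3 n)$ amortized update time and $O(n^2\log^3 n)$ space. For every fixed $0<\epsilon\le1$, it also has one with $O(n^{2+\epsilon})$ amortized update time and $O(n^2)$ space.
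\end{corollary}

\section{Concluding remarks}\label{S-concl}

We showed that the cubic number of locally shortest paths in a dense graph need not be paid for in space, even when the weights and the updates are chosen by an adversary. It is enough to examine each such path when it is born, to list it again a few times, and to remember a few witnesses for each pair of vertices.

Negative cycles can be allowed, in the manner of Thorup \cite{Thorup04}. A new vertex first joins a waiting list. After each update we insert waiting vertices, one at a time, until the list is empty or the next one would close a negative cycle. This can be tested in $O(n^2)$ time from the distance matrix. The graph has a negative cycle exactly when some vertex is left waiting, and otherwise all distances are available. Each vertex is inserted at most once and at most one test fails per update, so the bounds of Theorem~\ref{T-main} do not change.

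Two questions remain. The first is whether $O(n^2)$ space can be combined with $\Ot(n^2)$ update time. Each of our three hierarchies, of layers, batches and witnesses, contributes a factor of $\ell$ to the space. The second concerns single updates. Our bounds are amortized, and one deletion may give birth to $\Omega(n^3)$ LSPs. We do not know how to obtain the same bounds in the worst case with a deterministic algorithm for real weights.

\end{document}
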